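# Linear Syzygies of Toric Surfaces and Their Divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the homogeneous coordinate ring of the complex toric surface given by a lattice polygon with $n$ lattice points and lattice width $w$. The surface lies on a rational normal scroll, which forces the linear strand of the resolution of $R$ to have length at least $n-w-2$. Castryck, Cools, Demeyer, and Lemmens conjectured that this is the exact length, except for an explicit list of polygons where the length is $n-w-1$. We prove their conjecture. We also prove Green's conjecture on canonical syzygies for every smooth curve on every complex toric surface.

## Introduction.

Fix a two-dimensional lattice polygon $\Delta$ with $n$ lattice points. The associated toric surface in $\mathbb P^{n-1}$ has homogeneous coordinate ring
$$R=\mathbb C[\,x^iy^jt\mid (i,j)\in\Delta\cap\mathbb Z^2\,],$$
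a quotient of a polynomial ring $S$ in $n$ variables. The length $\lambda(\Delta)$ of the linear strand is the largest $p$ with $\operatorname{Tor}^S_p(R,\mathbb C)_{p+1}\ne0$, or zero if there is no such $p$. Put $\ell(\Delta)=n-\lambda(\Delta)$.

Write $\cong$ for unimodular equivalence. The lattice width $w$ of $\Delta$ is the least height of a horizontal strip containing a polygon equivalent to $\Delta$. The rows of lattice points in such a strip are the blocks of a scroll matrix with at least $n-w-1$ columns, and the two by two minors of this matrix vanish in $R$. The Eagon–Northcott complex therefore gives $\ell(\Delta)\le w+2$.

Let $\Sigma$ be the standard triangle, let $\Upsilon_d$ be the triangle with vertices $(-1,-1)$, $(d,0)$, $(0,d)$, and let $\Upsilon=\Upsilon_1$. Call $\Delta$ *exceptional* if it is equivalent to $2\Upsilon$, or to $d\Sigma$ or $\Upsilon_d$ with $d\ge2$. Castryck, Cools, Demeyer, and Lemmens [CCDL1] showed that exceptional polygons satisfy $\ell(\Delta)\le w+1$, and they conjectured that
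$$\ell(\Delta)=\begin{cases}w+1&\text{if $\Delta$ is exceptional,}\\ w+2&\text{otherwise.}\end{cases}$$
They proved this for $w\le6$, in part by machine computation. The effective gonality theorem of Niu and Park [NP] applies when $\Delta$ has at least $w+2$ boundary lattice points. However, polygons of arbitrarily large width can have only three. We prove the conjecture for all polygons.

A companion problem concerns divisors. Green's conjecture [G] predicts that the linear strand of a canonical curve $C$ of genus $g$ has length $g-2-\operatorname{Cliff}(C)$; see [F] for a recent survey. It is known for smooth plane curves [Lo], for curves on Hirzebruch surfaces [A1], and, under mild hypotheses, for curves on rational surfaces with an anticanonical pencil [LC]. A toric surface need not have such a pencil. For arbitrary smooth curves on toric surfaces, the conjecture is proved in [CCDL2] when $g\le32$ or $\operatorname{Cliff}(C)\le6$. We remove these restrictions.

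One step, Corollary 1.4, draws on the way Kustin, Polini, and Ulrich [KPU] treat divisors on scrolls. They describe the ideal of a divisor as a truncation in a monomial grading, and they extract an exact invariant from a filtration without finding a minimal resolution. We use a similar truncation at a single edge of a polygon.

In Section one we filter a coordinate ring by the powers of one generator. For toric rings, the first factor is controlled by a truncation. In Section two this settles the polygons whose curves are smooth plane curves, for which the later arguments fail. In Section three we count pencils on the curves of the remaining polygons, treating the interior and the boundary separately. The count is modeled on those of Aprodu and Farkas [AF] and Lelli-Chiesa [LC]. Its new feature is that it holds for any fixed boundary coefficients and controls the values of a pencil on the boundary. In Section four we turn the count into a vanishing theorem, using Voisin's theorem [V] and Aprodu's gluing method [A2]. Section five gives the length of the linear strand. In Section six the monomial ideal of the boundary lets us pass from general curves to all smooth curves.

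We work over $\mathbb C$ throughout, and we quote the cases $w\le6$ from [CCDL1, CCDL2].

## 1. Filtration.

In Lemma 1.3 we compare the linear strand of a variety with that of its projection from one of its points. Corollary 1.4 is the monomial case.

**Data 1.1.** Let $T$ be a graded domain with $T_0=\mathbb C$ and $T_1$ finite-dimensional. For a subspace $V\subseteq T_1$, let $R_V=\operatorname{Sym}V/I$ be the subalgebra it generates. For $p\ge1$, let $\mathcal K_p(V)$ be the kernel of the Koszul map
$$\partial:\ \textstyle\bigwedge^{p-1}V\otimes I_2\longrightarrow\bigwedge^{p-2}V\otimes\operatorname{Sym}^3V .$$
This space is $\operatorname{Tor}_p^{\operatorname{Sym}V}(R_V,\mathbb C)_{p+1}$. When $V=T_1$, it is also $\operatorname{Tor}_p^{\operatorname{Sym}V}(T,\mathbb C)_{p+1}$.

Let $\lambda(V)$ be the largest $p$ with $\mathcal K_p(V)\neq0$, or zero if there is none, and let $\ell(V)=\dim V-\lambda(V)$. We apply this notation to a set of monomials through its span, and to a line bundle through its global sections. The following facts are standard.

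- (a) $\mathcal K_p(V)\ne0$ for $1\le p\le\lambda(V)$.
- (b) If $V'\subseteq V$, then $\lambda(V')\le\lambda(V)$.
- (c) If a non-zero $F\in T_1$ generates a prime ideal, then $\lambda(T_1)=\lambda((T/FT)_1)$.

Now let $V'\subset V$ be the hyperplane of forms vanishing at some point of $\operatorname{Proj}R_V$, and choose $v\in V\setminus V'$. Write $R'=R_{V'}$. In the filtration
$$R'\subseteq R'+vR'\subseteq R'+vR'+v^2R'\subseteq\cdots$$
of $R_V$, the factor $(R'+vR')/R'$ is $(R'/J)(-1)$, where $J=\{u\in R'\mid vu\in R'\}$. No element of $I_2$ involves $v^2$. So every element of $I_2$ has the form $q+vu$, with $q\in\operatorname{Sym}^2V'$ and $u\in J_1$.

**Observation 1.2.** *Every $Q\in\mathcal K_p(V)$ can be written as*
$$Q=Q_0+va+v\wedge Q_1,$$
*where $Q_0\in\bigwedge^{p-1}V'\otimes\operatorname{Sym}^2V'$, $a\in\bigwedge^{p-1}V'\otimes J_1$, and $Q_1=-\partial a$ lies in $\mathcal K_{p-1}(V')$. (For $p=1$, read $Q_1=0$.)*

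*Proof.* A priori, $Q=Q_0+va+v\wedge(Q_1+va')$, where $Q_0,Q_1,a,a'$ do not involve $v$. The equation $\partial Q=0$ gives
$$\partial Q_0+v(\partial a+Q_1)+v^2a'=0\quad\text{and}\quad\partial(Q_1+va')=0 .$$
Thus $a'=0$ and $\partial a=-Q_1$. It follows that $Q_1$ is a cycle with coefficients in $I_2\cap\operatorname{Sym}^2V'$. ∎

Part (a) of the next lemma is known; see [A1] for curves, [CCDL1] for toric surfaces, and [HK] for inner projections in general. Part (b) rests on the argument for Green's vanishing theorem [G].

**Lemma 1.3.** *With the above notation,*

- (a) $\lambda(V)\le\lambda(V')+1$, *and*
- (b) $\lambda(V)\le\max\{\lambda(V'),\dim J_1\}$.

*Proof.* (a) Put $p=\lambda(V')+1$. For $x\in\operatorname{Proj}R_V$, let $V_x$ be the hyperplane of forms vanishing at $x$. The spaces $\mathcal K_p(V_x)$ are the fiberwise kernels of a map of vector bundles. One of them is zero, so the general one is zero.

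Let $Q\in\mathcal K_{p+1}(V)$. By Observation 1.2, the contraction of $Q$ with $x$ lies in $\mathcal K_p(V_x)$, so it vanishes for general $x$. General points span $V^*$, and hence $Q=0$.

(b) Let $p>\dim J_1$, and write $Q\in\mathcal K_p(V)$ as in Observation 1.2. The coefficients of $\partial a$ vanish on $\operatorname{Proj}R'$. Therefore the contraction of $a$ with points $x_1,\dots,x_{p-1}$ of that variety is an element of $J_1$ which vanishes at every $x_i$. For general points such an element is zero. So $a=0$, then $Q_1=0$, and $Q\in\mathcal K_p(V')$. ∎

We identify monomials with their exponent vectors.

**Corollary 1.4.** *Let $\Gamma=\Gamma'\cup\{v\}$ be a set of monomials of one degree, with $v$ outside the convex hull of $\Gamma'$. Let $h$ be the number of $u\in\Gamma'$ such that $uv$ is not a product of two elements of $\Gamma'$. Then*
$$\ell(\Gamma)\ge\ell(\Gamma')\quad\text{and}\quad\ell(\Gamma)\ge\min\{\ell(\Gamma'),h\}+1 .$$
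*If a variable $x$ divides every element of $\Gamma'$ but does not divide $v$, then $h$ counts every $u\in\Gamma'$ with $\deg_xu=1$.*

*Proof.* The coordinate point of the vertex $v$ lies on the toric variety, and $\dim J_1=|\Gamma'|-h$. So Lemma 1.3 gives both inequalities. In the last situation, every product of two elements of $\Gamma'$ is divisible by $x^2$. Hence $J_1$ lies in the truncation $\deg_x\ge2$. ∎

Removing vertices one at a time, we see that $\ell(\Gamma)\ge\ell(\Gamma'')$ whenever a subset $\Gamma''\subseteq\Gamma$ contains all points of $\Gamma$ in its own convex hull.

## 2. Plane polygons.

In this section we use Corollary 1.4 to treat the polygons that define smooth plane curves.

**Proposition 2.1.** *Let $e\ge4$, and let $\Delta\subseteq e\Sigma$ be a lattice polygon with the same interior lattice points as $e\Sigma$. Then either $\ell(\Delta)\ge e+1$, or else $\Delta\cong\Upsilon_{e-2}$ and $\ell(\Delta)\ge e$.*

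*Proof.* View the lattice points of $\Delta$ as a set $\Gamma$ of monomials of degree $e$ in $x,y,z$. The interior points form the set $\Gamma_0$ of all multiples of $xyz$, which is a copy of $(e-3)\Sigma$.

We have $\ell(\Gamma_0)\ge e-2$. For $e\le6$ this follows from the classical values $\ell(\Sigma)=\ell(2\Sigma)=3$ and $\ell(3\Sigma)=4$. For $e\ge7$ it follows by induction on $e$.

For each variable, exactly $e-2$ elements of $\Gamma_0$ have degree one in that variable. Since $\Gamma_0$ is interior to $\Delta$, each variable is missing from some element of $\Gamma$ and has degree at least $e-1$ in some element of $\Gamma$. After permuting the variables, we are in one of three cases.

1. $\Gamma$ contains $x^{e-1}y$, $z^{e-1}x$, and $y^{e-1}z$.
2. $\Gamma$ contains $x^{e-1}y$, $y^{e-1}x$, and $z^{e-1}x$.
3. $\Gamma$ contains neither $z^{e-1}x$ nor $z^{e-1}y$.

Indeed, if no permutation puts us in case 3, then there is a map $\pi$ on the variables, without fixed points, such that $u^{e-1}\pi(u)\in\Gamma$ for $u=x,y,z$. This map has a cycle of length three or two.

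In each case we enlarge $\Gamma_0$ one monomial at a time. Every set we form meets each side of $e\Sigma$ in an interval, so its value of $\ell$ is a lower bound for $\ell(\Gamma)$.

*Case 1.* Adjoin $x^{e-1}y$. The grading $\deg_z$ gives $h\ge e-2$, so $\ell\ge e-1$.

Adjoin $z^{e-1}x$. The grading $\deg_y$ gives $h\ge e-1$, because $x^{e-1}y$ is now counted. So $\ell\ge e$.

Adjoin $y^{e-1}z$. The grading $\deg_x$ accounts for $e-1$ monomials, one of them $z^{e-1}x$. The monomial $x^{e-1}y$ is counted as well. Its product with $y^{e-1}z$ has $z$-degree one, and it is the only element of the previous set with $z$-degree zero. Thus $h\ge e$ and $\ell\ge e+1$.

*Case 2.* Adjoin $x^{e-1}y$, and then $x^{e-2}y^2,\dots,xy^{e-1}$. This gives $\ell\ge e-1$. Adjoin $z^{e-1}x$ to get $\ell\ge e$, as in Case 1.

Finally, adjoin any element of $\Gamma$ that is not divisible by $x$. The grading $\deg_x$ gives $h\ge e$, because both $xy^{e-1}$ and $xz^{e-1}$ are counted. So $\ell\ge e+1$.

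*Case 3.* Here $z^e\in\Gamma$. By convexity, it is the only element of $\Gamma$ not divisible by $xy$. Hence $\Delta$ is the triangle with vertices $x^{e-1}y$, $xy^{e-1}$, $z^e$, and $\Delta\cong\Upsilon_{e-2}$.

Adjoin $x^{e-1}y,\dots,xy^{e-1}$ to get $\ell\ge e-1$. Then adjoin $z^e$. The grading $\deg_y$ gives $h\ge e-1$, so $\ell\ge e$. ∎

## 3. Pencils.

In Theorem 3.8 we bound the families of pencils on a general curve with prescribed boundary coefficients. A negative bound on a dimension means that the set is empty.

Let $\Delta^{(1)}$ be the convex hull of the interior lattice points of $\Delta$. We use three known results.

- The lattice width of $\Delta^{(1)}$ is $w-2$ unless $\Delta\cong w\Sigma$ [CC1].
- If $\Delta^{(1)}$ is two-dimensional, then moving each of its edges out by lattice distance one produces a polygon containing $\Delta$ [HS].
- A general curve with Newton polygon $\Delta$ and genus at least four has Clifford index equal to the lattice width of $\Delta^{(1)}$, unless $\Delta^{(1)}$ is equivalent to $\Upsilon$, $2\Upsilon$, or a multiple of $\Sigma$ [K, CC2].

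Since $\Upsilon$ and $2\Upsilon$ have lattice width at most four, these results give the following alternative.

**Theorem 3.1.** *If $w\ge7$, then one of the following holds.*

- (a) *$\Delta$ is equivalent to a polygon as in Proposition 2.1, and either $\Delta\cong e\Sigma$ or $w=e-1$.*
- (b) *A general curve with Newton polygon $\Delta$ has Clifford index $w-2$.*

**Data 3.2.** Let $X$ be a smooth projective toric surface. Its boundary $\Theta$ is a cycle of rational curves, and $K_X=-\Theta$. Let $L$ be a nef line bundle whose polygon $\Delta$ has $w\ge7$ and satisfies Theorem 3.1(b).

Fix $F_0\in H^0(L)$ defining a smooth curve which avoids the nodes of $\Theta$. Let $g$ be its genus, let $D$ be the divisor it cuts on $\Theta$, and let $b=\deg D$. The divisor $D$ may be non-reduced. We have
$$L^2=2g-2+b,\qquad h^0(L)=g+b,\qquad h^0(L-\Theta)=g .$$
The space $H^0(L-\Theta)$ is spanned by the interior monomials of $\Delta$.

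Let $U\subseteq F_0+H^0(L-\Theta)$ be the open set of those $F$ whose curve $C_F$ is smooth. Then $\dim U=g$, and each $C_F$ is irreducible and meets $\Theta$ in $D$.

By Carathéodory's theorem, we may choose three distinct edges of $\Delta$ whose inner normals $\rho_1,\rho_2,\rho_3$ have the origin in their convex hull. Choose a point of $D$ on each of the corresponding components of $\Theta$, and let $Z$ be the sum of these three points.

Every nef line bundle on $X$ is globally generated and has no higher cohomology. Its sections are spanned by the monomials of a lattice polygon, which may degenerate to a segment or a point.

**Observation 3.3.** *If $N$ is a non-trivial nef line bundle on $X$, then some section of $N$ vanishes at one point of $Z$ but not at another.*

*Proof.* Let $P$ be the polygon of $N$. The monomials that do not vanish at the $i$-th point of $Z$ are those in the face of $P$ where $\rho_i$ is minimal. Suppose that these three faces coincide. A convex combination of the $\rho_i$ is zero, so some $\rho_i$ is constant on $P$. The common face is then $P$ itself, and all three $\rho_i$ are constant on $P$. They span the plane, so $P$ is a point. This is a contradiction. ∎

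Let $F\in U$ and $C=C_F$. Let $f=(f_0:f_1):C\to\mathbb P^1$ have degree $d\ge1$, and put $A=f^*\mathcal O(1)$. Call $f$ *complete* if $h^0(A)=2$. Following Lazarsfeld [La], define a bundle $E$ of rank two on $X$ by the exact sequence
$$0\longrightarrow E^*\longrightarrow\mathcal O_X^2\xrightarrow{(f_0,f_1)}A\longrightarrow0 .\tag{3.4}$$
Dualizing gives $\sigma:\mathcal O_X^2\to E$. We identify $\det E$ with $L$ so that $\det\sigma=F$.

One has $c_2(E)=d$, $\chi(E^*)=g+1-d$, and $H^0(E^*)=0$. If $f$ is complete, then $H^1(E^*)=0$, and so $H^1(E(-\Theta))=0$ by Serre duality. Write $\mathcal E$ for the bundle of traceless endomorphisms of $E$.

The first paragraph of the next proof follows Donagi and Morrison [DM].

**Lemma 3.5.** *Suppose that $d\le g-w+3$ and $H^0(\mathcal E)\neq0$. Then there are a non-trivial nef line bundle $N$ and sections $s,t\in H^0(N)$ such that*

- (a) *$s$ and $t$ have finitely many common zeros, and $f_0s+f_1t=0$ on $C$;*
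- (b) *$2N-L$ is either trivial or not effective; and*
- (c) *$L\cdot N-2h^0(N)\ge w-4$.*

*Proof.* A non-zero traceless endomorphism either splits $E$ or is nilpotent. In both cases there is an exact sequence
$$0\longrightarrow M\longrightarrow E\xrightarrow{\ \psi\ }N\otimes\mathcal I_\xi\longrightarrow0,$$
where $M$ and $N$ are line bundles, $M+N=L$, and $\xi$ is finite. In the nilpotent case $M-N$ is effective.

In the split case we may interchange $M$ and $N$. If either difference is effective, we arrange that $M-N$ is. Otherwise we arrange that $h^0(K_X+N)\le h^0(K_X+M)$. This inequality and (b) now hold in every case.

Put $(s,t)=\psi\sigma$. These sections generate $N$ away from $C\cup\xi$, and they satisfy $f_0s+f_1t=0$ on $C$ by (3.4). So $N$ is effective. It is non-trivial because $H^0(E^*)=0$. The bundle $M$ is also effective and non-trivial, either by symmetry or because $M-N$ is effective.

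Hence $H^0(N-L)=H^0(-M)=0$, and no non-zero section of $N$ vanishes on a curve of $|L|$. This proves (a), and (a) implies that $N$ is nef.

Riemann–Roch gives
$$g=\chi(K_X+M)+\chi(K_X+N)+M\cdot N-1 .$$
Here $M\cdot N\le c_2(E)=d$, and both adjoint bundles have $H^2=0$. If $h^0(K_X+M)\le1$, then $g\le d+1\le g-w+4$, which is false. Thus $h^0(K_X+M)\ge2$.

Let $C'\in|L|$ be general. Restriction to $C'$ is injective on $H^0(N)$ and on $H^0(K_X+M)$. Also, $(K_X+M)|_{C'}=K_{C'}-N|_{C'}$. So $N|_{C'}$ contributes to the Clifford index of $C'$, and
$$w-2\le L\cdot N-2\,(h^0(N)-1).\qquad∎$$

**Lemma 3.6.** *Fix a non-trivial nef line bundle $N$, and put $\beta=N\cdot\Theta$. As $(F,f,s,t)$ runs through all quadruples satisfying Lemma 3.5(a), the boundary data*
$$(f|_D,\ s|_\Theta,\ t|_\Theta)$$
*form a set of dimension at most $2\beta$. If $f$ is required to be constant on $Z$, then the dimension is at most $2\beta-1$.*

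*Proof.* Consider a line bundle on $\Theta$ with non-negative degree on each component and total degree $k$. It has $k$ independent sections if $k>0$, and at most one if $k=0$.

Stratify the data by the largest divisor $D_0\le D$ on which both $s|_\Theta$ and $t|_\Theta$ vanish. The equation $f_0s+f_1t=0$ determines $f$ on the subscheme $D-D_0$. So, once $s|_\Theta$ and $t|_\Theta$ are given, $f|_D$ depends on at most $\deg D_0$ parameters.

The sections $s$ and $t$ do not both vanish on any component of $\Theta$. Hence $N|_\Theta(-D_0)$ has non-negative degree on each component.

If $\deg D_0<\beta$, then the stratum has dimension at most
$$2(\beta-\deg D_0)+\deg D_0=2\beta-\deg D_0 .$$
If $\deg D_0=\beta$, then it has dimension at most $\beta+2$. In this case $\beta\ge3$, for otherwise the polygon of $N$ would be a primitive segment, and $s,t$ would be a basis of $H^0(N)$ with no common zero. Thus every stratum with $D_0\ne0$ has dimension at most $2\beta-1$.

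On the stratum $D_0=0$ we have $f|_D=(t:-s)|_D$. By Observation 3.3, constancy on $Z$ is a non-trivial polynomial condition on the $2\beta$-dimensional space $H^0(N|_\Theta)^2$. ∎

**Proposition 3.7.** *Let $H_d$ be the scheme of pairs $(F,f)$, where $F\in U$ and $f:C_F\to\mathbb P^1$ is complete of degree $d$.*

- (a) *If $d\le g-w+2$, then $\dim H_d\le g+d-w+3$.*
- (b) *If $d\le g-w+3$, then the locus in $H_d$ where $f$ is constant on $Z$ has dimension at most $g+d-w+2$.*

*Proof.* **The locus where $H^0(\mathcal E)=0$.** We bound the fibers of the map
$$H_d\longrightarrow\operatorname{Mor}(D,\mathbb P^1),\qquad(F,f)\longmapsto f|_D .$$
Let $\mathcal G$ be the cokernel of the injection $\mathcal E\to E^2$ given by $\eta\mapsto\eta\sigma$.

Sequence (3.4) stays exact on $\Theta$, and $F|_\Theta$ is fixed. So $f|_D$ determines the restriction of $(E,\sigma)$ to $\Theta$, together with the identification of its determinant. A tangent vector to a fiber therefore gives a first-order deformation of $(E,\sigma)$ which has determinant $L$ and is trivialized along $\Theta$.

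Locally, extend the trivialization of the deformed bundle away from $\Theta$, respecting determinants. The derivative of $\sigma$ is then a local section of $E^2(-\Theta)$, well defined modulo $\mathcal E(-\Theta)$. These sections patch to a global section of $\mathcal G(-\Theta)$. The pair $(E,\sigma)$ determines $(F,f)$, so the tangent space of the fiber embeds in $H^0(\mathcal G(-\Theta))$.

We have $H^1(E(-\Theta))=0$ and $H^2(\mathcal E(-\Theta))=H^0(\mathcal E)^*=0$. Hence $H^1(\mathcal G(-\Theta))=0$. Serre duality and Riemann–Roch give
$$\chi(\mathcal G(-\Theta))=2\chi(E^*)-\chi(\mathcal E)=2(g+1-d)-(3+L^2-4d)=2d+1-b .$$
So the fibers have dimension at most $2d+1-b$.

The target has dimension $b$, and the maps that are constant on $Z$ form a subset of dimension $b-2$. We obtain the bounds $2d+1$ in (a) and $2d-1$ in (b). These suffice in the stated ranges of $d$.

**The locus where $H^0(\mathcal E)\ne0$.** This locus is covered by the images of countably many schemes $H_{d,N}$. Here $N$ is a non-trivial nef line bundle satisfying (b) and (c) of Lemma 3.5. The scheme $H_{d,N}$ parametrizes the quadruples $(F,f,s,t)$ with $(F,f)\in H_d$ that satisfy (a) of that lemma.

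By (3.4), such a quadruple gives a map $\psi:E\to N$ with $\psi\sigma=(s,t)$. The image of $\psi$ is $N\otimes\mathcal I_\xi$ for a finite local complete intersection $\xi$, and the kernel is $M=L-N$. Let $\mathcal G'$ be the cokernel of the injection
$$\mathcal E\longrightarrow E^2\oplus(E^*\otimes N),\qquad\eta\longmapsto(\eta\sigma,-\psi\eta).$$
We apply the preceding argument to $(E,\sigma,\psi)$. It embeds the tangent space of a fiber of the boundary data map of Lemma 3.6 in $H^0(\mathcal G'(-\Theta))$.

Let $\mathcal B$ be the complex $\mathcal E\to E^*\otimes N$, placed in degrees $0$ and $1$. Since $H^1(E(-\Theta))=0$, the group $H^1(\mathcal G'(-\Theta))$ embeds in the hypercohomology group $\mathbb H^2(\mathcal B(-\Theta))$.

Identify $\mathcal E^*$ with $\operatorname{Sym}^2E\otimes L^{-1}$. Up to a scalar, the dual of $\mathcal B$ is the multiplication map
$$M\otimes E\otimes L^{-1}\longrightarrow\operatorname{Sym}^2E\otimes L^{-1}.$$
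This map is injective, with cokernel $\mathcal I_\xi^2(2N-L)$. Serre duality now gives
$$h^1(\mathcal G'(-\Theta))\le\varepsilon:=h^0(\mathcal I_\xi^2(2N-L)).$$
By Lemma 3.5(b), $\varepsilon=0$ unless $L=2N$ and $\xi=\emptyset$. That case occurs exactly when $L=2N$ and $d=N^2$. Then $\varepsilon=1$, and $E\cong N\oplus N$ because $H^1(\mathcal O_X)=0$.

Twisting (3.4) by $N-\Theta$ yields
$$\chi(E^*\otimes N(-\Theta))=2(h^0(N)-\beta)-(d+L\cdot N-b+1-g).$$
Add $\chi(\mathcal G(-\Theta))=2d+1-b$ and use Lemma 3.5(c). The result is
$$\chi(\mathcal G'(-\Theta))=g+d-L\cdot N+2h^0(N)-2\beta\le g+d-w+4-2\beta .$$
By Lemma 3.6, $\dim H_{d,N}\le g+d-w+4+\varepsilon$. The bound drops by one on the locus where $f$ is constant on $Z$.

The non-empty fibers of $H_{d,N}\to H_d$ are open subsets of $\operatorname{Hom}(E,N)$. They have dimension at least $1+\varepsilon$. Both assertions follow. ∎

We next remove the assumption of completeness. For $W=0$ or $W=Z$, let $P_d(W)$ be the variety of pairs $(B,[f])$ on $C=C_F$, where $B\ge W$ is a divisor of degree $d$ and $[f]$ is a line in $H^0(\mathcal O_C(B))/\mathbb C$. Such a pair is a pencil, possibly with base points, together with a member that contains $W$. In particular, $P_d(0)$ is a $\mathbb P^1$-bundle over the variety $G^1_d$ of all pencils of degree $d$.

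**Theorem 3.8.** *Adopt Data 3.2, and let $C=C_F$ for a general $F\in U$. Then*

- (a) $\dim G^1_d\le d-w$ *for $d\le g-w+2$, and*
- (b) $\dim P_d(Z)\le d-w-1$ *for $d\le g-w+3$.*

*Proof.* Assertion (a) says that $\dim P_d(0)\le d-w+1$. We prove (a) and then (b), each by induction on $d$. Divide $P_d(W)$ into three parts.

*The polar divisor of $f$ is $B$, and $h^0(B)=2$.* The bound follows from Proposition 3.7 after subtracting $\dim U=g$ and $\dim\operatorname{PGL}_2=3$. For (b), note that a base point free pencil has at most one member containing $Z$.

*The polar divisor of $f$ is $B$, and $h^0(B)=j+2\ge3$.* Here $d\ge4$, so there is a point $q\le B-W$. Since $|B|$ is base point free, $h^0(B-q)=j+1$. By Riemann–Roch, the system $|K_C-(B-q)|$ is non-empty and has $q$ as a base point. Hence $B-q$ determines $B$ up to finitely many choices.

The fiber of $P_d(W)$ over $B$ has dimension $j$, and the fiber of $P_{d-1}(W)$ over $B-q$ has dimension $j-1$. So this part has dimension at most $\dim P_{d-1}(W)+1$.

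*The function $f$ lies in $H^0(B-q)$ for some point $q\le B$.* The pairs with $B-q\ge W$ again contribute at most $\dim P_{d-1}(W)+1$.

For the remaining pairs, $W=Z$ and $q$ is a point of $Z$. Let $q'$ be another point of $Z$. The pair $(B-q,[f])$ is a pencil of degree $d-1$ together with a member through $q'$. If $q'$ is not a base point, then the pencil determines this member, and these pairs contribute at most $\dim G^1_{d-1}$. If $q'$ is a base point, then they contribute at most $\dim P_{d-2}(0)$. By (a), both numbers are at most $d-w-1$. ∎

## 4. Vanishing.

In Theorem 4.2 we convert the bounds on pencils into bounds on linear strands. The main tool is the following result. For smooth curves it combines the theorems of Hirschowitz and Ramanan [HR] and Voisin [V]. The extension to stable curves is due to Aprodu [A2].

**Theorem 4.1.** *Let $Y$ be a stable curve of genus $2p+1\ge5$ with $\omega_Y$ very ample. If the linear strand of the canonical ring of $Y$ has length at least $p$, then $Y$ is a limit of smooth curves of gonality at most $p+1$.*

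We recall why reducible curves are allowed. On the open set of stable curves with very ample dualizing sheaf, the syzygy condition is locally the vanishing of a determinant. The only boundary divisor that meets this open set is the closure of the locus of irreducible nodal curves. Voisin's theorem, applied to nodal hyperplane sections of K3 surfaces, shows that the determinant does not vanish along that divisor. So its zero locus is the closure of its zero locus among smooth curves.

The gluing construction in the next proof is Aprodu's [A2].

**Theorem 4.2.** *Adopt Data 3.2, and let $C=C_F$ for a general $F\in U$. Then*
$$\lambda(K_C)\le g-w\quad\text{and}\quad\lambda(K_C+Z)\le g-w+1 .$$

*Proof.* Put $\delta=g-2w+3$. The Clifford index of a curve of genus $g$ is at most $(g-1)/2$, so $\delta\ge0$. Choose $\delta$ general pairs of points $(x_i,y_i)$ on $C$.

Consider a $k$-dimensional family of base point free pencils. The $j$-tuples of pairs that are identified by some member of the family form a subset of $C^{2j}$ of dimension at most $k+j$. Therefore, for each of the finitely many families in Theorem 3.8, the number of our pairs identified by a base point free member is at most the dimension of that family.

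Let $Y_0$ be the nodal curve obtained by gluing $x_i$ to $y_i$ for every $i$. Let $Y_1$ be obtained from $Y_0$ by attaching a copy of $\mathbb P^1$ at the three points of $Z$. For $\nu=0,1$, the curve $Y_\nu$ is stable of genus $2p+1$, where
$$p=g-w+1+\nu .$$
It is $3$-connected, and $C$ is not hyperelliptic by Theorem 3.8. Hence $\omega_{Y_\nu}$ is very ample [CFHR].

Restriction to $C$ is injective on $H^0(\omega_{Y_\nu})$. By the residue theorem, its image contains $H^0(K_C+\nu Z)$. The extra component of $Y_1$ is a line meeting $Y_0$ in three points, so it lies on every quadric containing $Y_0$. By Data 1.1(b), the linear strand of $Y_\nu$ has length at least $\lambda(K_C+\nu Z)$.

Suppose that $\lambda(K_C+\nu Z)\ge p$. By Theorem 4.1 and the theory of admissible covers [HM], some nodal curve $\widetilde Y$ with stable model $Y_\nu$ has a finite map of degree at most $p+1$ onto a tree of rational curves. Retract this tree onto the component that is the image of $C$. We obtain a morphism $\widetilde Y\to\mathbb P^1$ of degree at most
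$$p+1=w+\delta-1+\nu ,$$
which induces a non-constant map $f$ on $C$.

Let $d=\deg f$, and let $j$ be the number of indices with $f(x_i)=f(y_i)$. Each of the other $\delta-j$ pairs is joined in $\widetilde Y$ by its own chain of rational curves, and the morphism has positive degree on that chain. Likewise, if $\nu=1$ and $f$ is not constant on $Z$, then the morphism has positive degree on the connected subcurve that joins the points of $Z$.

If $\nu=0$, or if $f$ is not constant on $Z$, it follows that
$$d+(\delta-j)\le w+\delta-1 .$$
Then $d\le g-w+2$ and $j\ge d-w+1$. This contradicts Theorem 3.8(a).

If $\nu=1$ and $f$ is constant on $Z$, then
$$d+(\delta-j)\le w+\delta .$$
Now $d\le g-w+3$ and $j\ge d-w$. This contradicts Theorem 3.8(b). ∎

## 5. The linear strand.

We can now prove the conjecture of Castryck, Cools, Demeyer, and Lemmens.

**Theorem 5.1.** *Let $\Delta$ be a two-dimensional lattice polygon with $n$ lattice points and lattice width $w$. The linear strand of the associated complex toric surface has length $n-w-1$ if $\Delta$ is exceptional, and length $n-w-2$ otherwise.*

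*Proof.* It is shown in [CCDL1] that the length is at least the stated number, and that equality holds for $w\le6$. So we assume that $w\ge7$ and bound the length from above.

In case (a) of Theorem 3.1, apply Proposition 2.1. If $\Delta\cong e\Sigma$, then $w=e$ and $\ell(\Delta)\ge w+1$. Otherwise $w=e-1$. We then get $\ell(\Delta)\ge w+1$ if $\Delta\cong\Upsilon_{e-2}$, and $\ell(\Delta)\ge w+2$ for all other $\Delta$.

In case (b), let $X$ be a smooth toric surface whose fan refines the normal fan of $\Delta$. Adopt Data 3.2 with $F_0$ general, and let $C=C_F$ for a general $F\in U$. Adjunction gives $L|_C=K_C+D$. Since $H^1(\mathcal O_X)=0$, Data 1.1(c) gives
$$\lambda(\Delta)=\lambda(K_C+D).$$
Remove the $b-3$ points of $D-Z$ one at a time, applying Lemma 1.3(a) at each step. Theorem 4.2 then yields
$$\lambda(\Delta)\le\lambda(K_C+Z)+b-3\le g+b-w-2=n-w-2.\qquad∎$$

## 6. Green's conjecture.

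Theorem 4.2 concerns a general member of $U$. The monomial ideal of the boundary extends it to every member.

**Proposition 6.1.** *Adopt Data 3.2. The number $\lambda(K_{C_F})$ is the same for all $F\in U$.*

*Proof.* Let $R=\bigoplus_{q\ge0}H^0(qL)$, and let $\mathfrak a=\bigoplus_{q\ge0}H^0(qL-\Theta)$. The ideal $\mathfrak a$ is spanned by the monomials that have positive degree in each of the gradings given by the edges of $\Delta$. Consider the subring
$$T=\mathbb C[F_0]\oplus\mathfrak a\subseteq R .$$
Every $F\in U$ is congruent to $F_0$ modulo $\mathfrak a$, so $T=\mathbb C[F]\oplus\mathfrak a$.

The section $F$ does not vanish on any component of $\Theta$, so it is regular on $R/\mathfrak a$. Suppose that $G\in R_{q-1}$ and $FG\in T$. Then $FG\equiv cF^q$ modulo $\mathfrak a$ for some scalar $c$. Hence $G\equiv cF^{q-1}$, and $G\in T$. This shows that $FR\cap T=FT$.

Therefore $T/FT$ is a subring of the domain $\bigoplus_qH^0(C_F,qL)$. Its degree one part is $H^0(K_X+L)$, which restriction identifies with $H^0(K_{C_F})$. By Data 1.1(c), $\lambda(K_{C_F})=\lambda(T_1)$. The right side does not depend on $F$. ∎

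**Theorem 6.2.** *Let $C$ be a smooth irreducible projective curve of genus $g\ge4$ on a complex toric surface. Then $C$ satisfies Green's conjecture:*
$$\lambda(K_C)=g-2-\operatorname{Cliff}(C).$$

*Proof.* The inequality $\ge$ holds for every curve, by the theorem of Green and Lazarsfeld in the appendix to [G].

Complete and refine the fan so that the surface $X$ is smooth and projective and the strict transform of $C$ avoids the nodes of the boundary. This does not change the smooth curve $C$. The bundle $L=\mathcal O_X(C)$ has non-negative degree on every boundary curve, so it is nef. Let $\Delta$ be its polygon and $w$ the lattice width of $\Delta$. A monomial defines a map $C\to\mathbb P^1$ of degree $w$, so $\operatorname{Cliff}(C)\le w-2$.

If $w\le6$, then $\operatorname{Cliff}(C)\le4$, and the assertion is part of [CCDL2]. Assume that $w\ge7$.

In case (a) of Theorem 3.1, the curve $C$ has genus $\binom{e-1}{2}$ and is birational to a plane curve of degree $e$. That plane curve is therefore smooth, and Loose's theorem [Lo] applies.

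In case (b), adopt Data 3.2 with $F_0$ an equation of $C$. Proposition 6.1 and Theorem 4.2 give
$$\lambda(K_C)\le g-w\le g-2-\operatorname{Cliff}(C).\qquad∎$$
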